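\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\II}{\mathbb I}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dfc}{\mathrm{def}}

\begin{document}

\title{\bf Spatially Inhomogeneous Data and Gaussian White Noise:\\ Asymptotic Equivalence for Every Design\\ and in Every Dimension}
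\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study nonparametric regression with a known but otherwise arbitrary design distribution $G$, which may have zeros of any order, atoms or singular parts. With Gaussian errors, we prove that the model is asymptotically equivalent, in the sense of Le Cam, to Gaussian white noise on $L^2(G)$ for every $G$, whenever the response function lies in a ball of a reproducing kernel Hilbert space with a continuous kernel on a compact space. Over a Besov ball $B^s_{p,q}$ on $[0,1]^d$, equivalence holds for every design if and only if $s>d\max(1/2,1/p)$.

For H\"older smoothness $s>d/2$, we obtain the same conclusion for regular non-Gaussian responses, again under every design, and for density estimation. This extends Nussbaum's equivalence theorem to all dimensions at the optimal smoothness threshold. The proofs rest on a dimension-free inequality that aligns a random Gram matrix with its population counterpart and needs no lower bound on eigenvalues.

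\vspace{2mm}\noindent{\bf Keywords}: Asymptotic equivalence, Besov spaces, density estimation, inhomogeneous data, Le Cam distance, nonparametric regression, Skorokhod embedding.

\vspace{2mm}\noindent{\bf AMS Subject Classification}: Primary: 62B15; Secondary: 62G08, 62G07, 62G20.
\end{abstract}

\section{Introduction}

Suppose that an unknown function $f$ on a measurable space $\cX$ is observed through
\begin{equation}\label{reg}
y_i=f(x_i)+\xi_i,\qquad i=1,\ldots,n,
\end{equation}
where the $x_i$ have a known distribution $G$, the $\xi_i$ are standard Gaussian, and all these variables are independent. The data are spatially inhomogeneous when $G$ leaves parts of $\cX$ almost unsampled. For design densities with zeros, Ga\"iffas (2005, 2009) found pointwise and uniform rates of convergence. Antoniadis, Pensky and Sapatinas (2014) found the $L^2$ rates over Besov balls with $s\ge\max(1/2,1/p)$, for isolated zeros of polynomial or exponential order. They interpreted (\ref{reg}) as a spatially inhomogeneous ill-posed problem, a view developed by Pensky (2013). Related rates appear under the name of covariate shift; see, e.g., Zamolodtchikov (2026).

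Each of these results concerns a particular loss and a particular kind of design. For regular designs there is a single theorem behind all such calculations: the regression model is asymptotically equivalent to the white noise model
\begin{equation}\label{wn}
Y(u)=\int fu\,dG+n^{-1/2}W(u),\qquad u\in L^2(G),
\end{equation}
where $W$ is the isonormal Gaussian process on $L^2(G)$. Equivalence means that every decision problem with a bounded loss has asymptotically the same attainable risks in the two models. Brown and Low (1996) proved this for deterministic designs on an interval, and Brown, Cai, Low and Zhang (2002) for random designs on an interval with a density bounded away from zero. Carter (2006) treated two dimensions. Rei\ss{} (2008) reached the threshold $s>d/2$ in every dimension for periodic Sobolev classes, with equidistant or uniform random design. Meister (2011) treated functional linear regression, and Kroll (2025) regression on spheres.

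Beyond Gaussian errors, the sharp theory is univariate. Nussbaum (1996) proved that estimation of a density on $[0,1]$ with H\"older smoothness $s>1/2$ is equivalent to a white noise model, and Brown and Zhang (1998) showed that the threshold cannot be lowered. Refinements are due to Carter (2002), Brown, Carter, Low and Zhang (2004) and Ray and Schmidt-Hieber (2018). Grama and Nussbaum (1998, 2002) treated non-Gaussian regression at equidistant points. These proofs use the Hungarian construction or approximation by step functions. Step functions cannot exploit more than one derivative, whereas the natural threshold in dimension $d$ is $d/2$.

Our objective is to remove both restrictions, on the design and on the dimension. We prove that (\ref{reg}) and (\ref{wn}) are asymptotically equivalent for every $G$, and we determine exactly the Hilbert balls and Besov balls for which this is so. We then prove equivalence for non-Gaussian regression under every design, and for density estimation, in every dimension and for all H\"older exponents $s>d/2$. We know of no earlier equivalence theorem that covers arbitrary designs, or that reaches $s>d/2$ for these non-Gaussian models when $d\ge2$.

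The main tool is Lemma \ref{lem:key}. The idea of matching the empirical and population geometries by an isometry is due to Rei\ss{} (2008), who uses Gram--Schmidt orthogonalization of the Fourier basis. We instead solve a Lyapunov equation and absorb its quadratic remainder into extra coordinates, so no empirical Gram matrix is inverted. For non-Gaussian data we embed each score in a Brownian motion and apply the lemma at each instant. Skorokhod embedding was used for equivalence by Grama and Neumann (2006). Comparing a random quadratic variation with its mean is the method of Eldan, Mikulincer and Zhai (2020) for the high-dimensional central limit theorem. Passing from local to global equivalence by sample splitting follows Nussbaum (1996).

Section \ref{sec:form} sets out the notation and assumptions. Section \ref{sec:local} gives a non-asymptotic bound on the Le Cam distance. Section \ref{sec:gauss} treats Gaussian errors, and Section \ref{sec:nong} treats non-Gaussian responses and density estimation. Section \ref{sec:disc} is a discussion, and all proofs are in Section \ref{sec:proofs}.

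\section{Formulation of the problem}\label{sec:form}

Let $\cE=(P_f)$ and $\cE'=(P'_f)$ be experiments indexed by $f\in\cF$. The deficiency $\dfc(\cE,\cE')$ is the infimum, over randomizations $M$, of $\sup_f\sup_A|MP_f(A)-P_f'(A)|$. The Le Cam distance is
$$\Delta(\cE,\cE';\cF)=\max\{\dfc(\cE,\cE'),\dfc(\cE',\cE)\}.$$
We omit $\cF$ when it is clear. The following facts are standard (Le Cam, 1986; Torgersen, 1991).
\begin{itemize}
\item[(F1)] $\Delta(\cE,\cE';\cF)$ is the supremum of $\Delta(\cE,\cE';\cF_0)$ over finite sets $\cF_0\subset\cF$.
\item[(F2)] If the densities of two dominated experiments have the same joint law under the respective dominating probabilities, then $\Delta=0$. In particular, sufficient reductions and the addition of independent noise give equivalent experiments.
\item[(F3)] On a common sample space, $\Delta$ is at most the largest total variation distance between $P_f$ and $P_f'$.
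\end{itemize}
We write $\cR_n$ for the experiment (\ref{reg}) and $\cW_n$ for (\ref{wn}), where in the latter $n>0$ need not be an integer. Note that $\cW_n\otimes\cW_m$ is equivalent to $\cW_{n+m}$. All functions in $\cF$ are measurable. We denote Hilbert norms of vectors by $|\cdot|$ and the norm of $L^2(G)$ by $\|\cdot\|_2$. The constant $C$ may change from line to line.

\medskip\noindent{\bf Assumption A.} There is a map $\phi$ from $\cX$ into a Hilbert space, with totally bounded range, such that every $f\in\cF$ has the form $f(x)=\la v_f,\phi(x)\ra$ with $|v_f|\le1$.

\begin{remark}\label{rem:A}{\rm {\bf (Classes covered).} Assumption A holds for bounded subsets of any reproducing kernel Hilbert space with a continuous kernel on a compact space. Examples are the Sobolev spaces $H^t$, $t>d/2$, on a cube or a compact manifold, and the spaces of dominating mixed smoothness greater than $1/2$ on a cube of any dimension. A Besov ball on $[0,1]^d$ with $s>d\max(1/2,1/p)$ is bounded in $H^t$ for some $t>d/2$, and so is a H\"older ball with $s>d/2$. In these two cases $\phi$ is H\"older continuous, since $H^t$ embeds in a H\"older space.}
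\end{remark}

For non-Gaussian responses, let $(Q_\theta)$ be a family with positive densities $q_\theta$ on a Borel space, where $\theta$ ranges over a compact interval $\Theta$. The experiment $\cQ_N$ consists of $N$ independent pairs with
$$x_i\sim G,\qquad y_i\mid x_i\sim Q_{f(x_i)}.$$
We parametrize the family so that its Fisher information is a constant $\lambda\in(0,1]$. For a fixed family one takes $\lambda=1$. Small values of $\lambda$ are needed only for density estimation.

\medskip\noindent{\bf Assumption B.} There are constants $K_0,K_1,\ldots$ with the following properties.
\begin{itemize}
\item[(i)] There is a jointly measurable score $\ell_\theta(y)$ with $\EE_\theta\ell_\theta=0$, $\EE_\theta\ell_\theta^2=\lambda$ and $\EE_\theta|\ell_\theta|^k\le K_k\lambda$ for all $k\ge2$, and
$$\int\Big(\sqrt{q_{\theta+u}}-\sqrt{q_\theta}-\frac u2\,\ell_\theta\sqrt{q_\theta}\Big)^2\le K_0\lambda u^4,\qquad \theta,\ \theta+u\in\Theta.$$
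\item[(ii)] There is a statistic $T(y)$ with $\EE_\theta T^2\le K_0\lambda$ and $\EE_\theta T=\lambda\mu(\theta)$, where $\mu'\ge1/K_0$ and $|\mu^{(k)}|\le K_k$ for all $k\ge0$.
\end{itemize}

\begin{remark}{\rm {\bf (Responses covered).} Assumption B holds for additive errors with a positive density $p$, provided $\sqrt p$ has two square-integrable derivatives and the score $p'/p$ has all moments. One rescales $\theta$ and takes $T(y)=\tanh y$. This includes logistic, Student and Cauchy errors. It also holds for one-parameter exponential families, such as binary and Poisson responses, on a compact subinterval of the interior of the natural parameter space. Here $\theta$ is the variance-stabilizing parameter and $T$ is the natural statistic.}
\end{remark}

\section{A non-asymptotic bound on the Le Cam distance}\label{sec:local}

The following lemma underlies all our upper bounds. We write $\preceq$ for the order on symmetric matrices.

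\begin{lemma}\label{lem:key}
Let $S$ be a nonnegative definite $D\times D$ matrix, and let $V$ be a random $N\times D$ matrix with
$$\EE\,(V^TV-S)^2\preceq KS.$$
There is an orthogonal matrix $U$ of order $N+D$, which is a Borel function of $(V,S)$ alone, such that
$$\EE\,\big|U(Vv,0)-(0,S^{1/2}v)\big|^2\le K|v|^2\qquad\mbox{for all }v\in\RR^D.$$
\end{lemma}

For a finite family $\cH$ of functions and a measurable set $A$, let $\gamma(\cH;A)$ be the infimum of the numbers $\gamma$ for which there is a representation
\begin{equation}\label{fact}
h(x)=\la v_h,\phi(x)\ra,\qquad |\phi(x)|\le1,\quad |v_h|\le\gamma,\qquad h\in\cH,\ x\in A,
\end{equation}
in some Hilbert space. This is the usual norm of factorization through a Hilbert space. By projecting $\phi$ on the span of the $v_h$, we may always take $\phi$ measurable with values in $\RR^D$, $D=\#\cH$. For infinite $\cH$ we take the supremum over finite subfamilies.

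\begin{theorem}\label{th:local}
For every $n$, every $G$, every $f_0\in L^2(G)$ and every $A$ with $G(A)=1$,
$$\Delta(\cR_n,\cW_n;f_0+\cH)\le\frac{\gamma(\cH;A)}{\sqrt{2\pi}}.$$
\end{theorem}

The bound involves neither the sample size nor the dimension, and it requires no regularity of the design.

\section{Asymptotic equivalence when the errors are Gaussian}\label{sec:gauss}

To use Theorem \ref{th:local}, we first locate $f$ with part of the sample. Under Assumption A, let $e_m$ be the infimum of the radii for which $m$ balls cover $\phi(\cX)$, and set
$$\Psi(\eps)=\inf_{m\ge1}\,(\eps\sqrt m+4e_m).$$
Then $\Psi(\eps)\to0$ as $\eps\to0$. For the Besov and H\"older balls of Remark \ref{rem:A}, $e_m$ decays like a power of $m$. Hence, for some $\kappa>0$,
\begin{equation}\label{poly}
\Psi(\eps)\le C\eps^\kappa,\qquad 0<\eps\le1.
\end{equation}

\begin{lemma}\label{lem:loc}
Let Assumption A hold.

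{\rm(i)} If $\cH\subset\cF-\cF$ and $|h|\le\eps$ on $A$ for all $h\in\cH$, then $\gamma(\cH;A)\le\Psi(\eps)$.

{\rm(ii)} The class $\cF$ is totally bounded in the uniform norm, and for every $G$,
$$\omega(r):=\sup\{\|h\|_{L^\infty(G)}:\ h\in\cF-\cF,\ \|h\|_2\le r\}\to0\quad\mbox{as }r\to0.$$
\end{lemma}

\begin{lemma}\label{lem:split}
Let $\cF_0$ be finite, and let a set $\cN(f_0)\subset\cF_0$ be given for each $f_0\in\cF_0$. Suppose that an experiment $\cE_0$ admits an $\cF_0$-valued estimator with $\PP_f(f\notin\cN(\hat f))\le\beta$ for all $f\in\cF_0$. Then
$$\Delta(\cE_0\otimes\cE,\cE_0\otimes\cE';\cF_0)\le\beta+\max_{f_0}\Delta(\cE,\cE';\cN(f_0)).$$
\end{lemma}

\begin{theorem}\label{th:gauss}
Under Assumption A, $\Delta(\cR_n,\cW_n;\cF)\to0$ for every probability distribution $G$.
\end{theorem}

There are two obstructions to equivalence. In what follows, a Besov ball has $s>0$ and $1\le p,q\le\infty$, and consists of continuous functions on $[0,1]^d$.

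\begin{theorem}\label{th:lower}
We have $\limsup_n\Delta(\cR_n,\cW_n;\cF)>0$ in each of the following cases.

{\rm(i)} The class $\cF$ is bounded but not totally bounded in the uniform norm, and $G$ is a suitable discrete distribution.

{\rm(ii)} The class $\cF$ is a Besov or H\"older ball with $s\le d/2$, and $G$ is uniform.
\end{theorem}

\begin{corollary}\label{cor}
{\rm(i)} Over the unit ball of a reproducing kernel Hilbert space with a bounded kernel, $\cR_n$ and $\cW_n$ are asymptotically equivalent for every design if and only if the ball is totally bounded in the uniform norm.

{\rm(ii)} Over a Besov ball $B^s_{p,q}$, they are asymptotically equivalent for every design if and only if $s>d\max(1/2,1/p)$.
\end{corollary}

\begin{remark}{\rm {\bf (Design densities with zeros).} If $G$ has a density $g$ on $[0,1]$, then $\cW_n$ is equivalent to observing
$$dY(x)=\sqrt{g(x)}\,f(x)\,dx+n^{-1/2}\,dW(x).$$
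Thus, for $s>\max(1/2,1/p)$, the model of Antoniadis, Pensky and Sapatinas (2014) is asymptotically the inverse problem for multiplication by $\sqrt g$. This holds whatever the number and the order of the zeros, and whether or not $1/g$ is integrable.}
\end{remark}

\section{Non-Gaussian responses and density estimation}\label{sec:nong}

In this section $\cX=[0,1]^d$, and $\cF$ is a class of functions $f:\cX\to\Theta$ that is bounded in the H\"older space $C^s$, $s>d/2$. We put $n=N\lambda$. The local comparison now involves a pointwise envelope $\delta$ for the error of the preliminary estimator.

\begin{lemma}\label{lem:nong}
Let Assumption B hold, let $f_0\in\cF$, and let $\delta$ be measurable with $0\le\delta\le\eps\le1$. Put $\cN=\{f\in\cF:|f-f_0|\le\delta\ \ G\mbox{-a.e.}\}$. Then, with $\kappa$ as in {\rm(\ref{poly})},
$$\Delta(\cQ_N,\cW_n;\cN)^2\le C\Big(\eps^\kappa+n\int\delta^4\,dG\Big).$$
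The constant depends only on $\cF$ and on the constants in Assumption B.
\end{lemma}

The next lemma shows that a suitable envelope exists under every design.

\begin{lemma}\label{lem:pilot}
Let Assumption B hold, and fix $G$ and $\beta>0$. There are functions $\delta_n\ge0$ with
$$\sup_x\delta_n(x)\to0,\qquad n\int\delta_n^4\,dG\to0,$$
such that, for large $n$ and every finite $\cF_0\subset\cF$, each of $\cQ_N$ and $\cW_n$ admits an $\cF_0$-valued estimator with
$$\PP_f\big(|\hat f-f|\le\delta_n\ \ G\mbox{-a.e.}\big)\ge1-\beta,\qquad f\in\cF_0.$$
The functions $\delta_n$ depend on the family $(Q_\theta)$ only through $\Theta$ and the constants in Assumption B.
\end{lemma}

\begin{theorem}\label{th:nong}
Let Assumption B hold and let $s>d/2$. For every probability distribution $G$ on $[0,1]^d$,
$$\Delta(\cQ_N,\cW_{N\lambda};\cF)\to0\quad\mbox{as }N\lambda\to\infty.$$
The convergence is uniform over families with the same $\Theta$ and the same constants in Assumption B.
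\end{theorem}

Finally, fix $0<c<1<L$. Let $\cF^*$ be the class of probability densities $f$ with respect to $G$ such that $f\ge c$ and $\|f\|_{C^s}\le L$. Let $\cD_n$ be the experiment of $n$ independent draws from $f\,dG$, and let $\cP_n$ be that of a Poisson process with intensity $nf\,dG$. Let $\cW_n^*$ be the model (\ref{wn}) with $2\sqrt f$ in place of $f$.

\begin{theorem}\label{th:dens}
If $s>d/2$, then $\cD_n$, $\cP_n$ and $\cW_n^*$ are asymptotically equivalent over $\cF^*$, for every $d$ and every $G$. If $s\le d/2$ and $G$ is uniform, then $\limsup_n\Delta(\cD_n,\cW_n^*;\cF^*)>0$.
\end{theorem}

For $d=1$ and uniform $G$, these are the theorems of Nussbaum (1996) and of Brown and Zhang (1998).

\section{Discussion}\label{sec:disc}

The zeros of a design density change the rates of estimation, but they do not change the validity of the white noise approximation. For any loss with values in $[0,1]$, the minimax risks of two experiments differ by at most their Le Cam distance, and so do their Bayes risks. Questions about estimation, testing, confidence sets and adaptation under a degenerate design can therefore be studied in (\ref{wn}). As always with equivalence, unbounded losses need a separate integrability argument.

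The condition for equivalence is of a different kind from the entropy conditions that govern rates. The indicators of intervals form a Donsker class for every $G$, yet Theorem \ref{th:lower}(i) shows that equivalence fails for some design. The threshold in Corollary \ref{cor}(ii) is, apart from borderline cases, the one at which a Besov space embeds in a reproducing kernel Hilbert space of bounded functions (Sch\"olpple and Steinwart, 2023).

Some limitations remain. The distribution $G$ is known and fixed. The convergence cannot be uniform in $G$: the calculation proving Theorem \ref{th:lower}(i) also applies to $f(x)=\theta x$ when $G$ has mass $1/n$ at $1$ and the rest at $0$. We do not determine the exact order of the Le Cam distance. For non-Gaussian models we reach the optimal H\"older threshold, but not the full Besov range of Corollary \ref{cor}, because Lemma \ref{lem:nong} requires a pointwise envelope.

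\section{Proofs}\label{sec:proofs}

Section \ref{p1} proves the matrix inequality and the non-asymptotic bound. Section \ref{p2} proves Theorem \ref{th:gauss}, and Section \ref{p3} contains all the negative results. Lemmas \ref{lem:nong} and \ref{lem:pilot} are proved in Sections \ref{p4} and \ref{p5}, and are combined in Section \ref{p6}. By (F1), in the upper bounds we may assume that the parameter set is finite, provided the bounds do not depend on that set.

\subsection{Proofs of the statements in Section \ref{sec:local}}\label{p1}

{\bf Proof of Lemma \ref{lem:key}.} Put $E=V^TV-S$. The hypothesis implies that $E$ vanishes on $\ker S$ almost surely. On the exceptional event take $U=I$. Otherwise the symmetric matrix
$$X=\int_0^\infty e^{-tS}Ee^{-tS}\,dt$$
is well defined and solves $SX+XS=E$. (This equation also describes the linearization of the Bures metric; see Braunstein and Caves, 1994.) With $Z=S^{1/2}X$,
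$$(S^{1/2}+Z)^T(S^{1/2}+Z)=S+E+Z^TZ=V^TV+Z^TZ.$$
Thus the linear maps $v\mapsto(Vv,Zv)$ and $v\mapsto(0,S^{1/2}v+Zv)$ into $\RR^{N+D}$ have the same Gram matrix. Some orthogonal $U$ carries the first to the second, and the Gram--Schmidt procedure gives a Borel choice. Consequently,
$$\big|U(Vv,0)-(0,S^{1/2}v)\big|=\big|(0,Zv)-U(0,Zv)\big|\le2|Zv|.$$
For every vector $z$ we have $\int_0^\infty|S^{1/2}e^{-tS}z|^2dt\le|z|^2/2$ and
$$\la z,Zv\ra=\int_0^\infty\la S^{1/2}e^{-tS}z,\,Ee^{-tS}v\ra\,dt.$$
By the Cauchy--Schwarz inequality, $|Zv|^2\le\frac12\int_0^\infty|Ee^{-tS}v|^2dt$. Taking expectations,
$$4\,\EE|Zv|^2\le2K\int_0^\infty|S^{1/2}e^{-tS}v|^2dt\le K|v|^2.\qquad\Box$$

\medskip\noindent{\bf Proof of Theorem \ref{th:local}.} In both experiments we can subtract the known function $f_0$. Take a representation (\ref{fact}) in $\RR^D$. Let $V$ have rows $\phi(x_i)^T$, and put $S=n\int\phi\phi^TdG$. By independence,
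$$\EE(V^TV-S)^2\preceq n\int|\phi|^2\phi\phi^TdG\preceq S,$$
so Lemma \ref{lem:key} applies with $K=1$.

Append $D$ independent standard Gaussian variables to $(y_1,\ldots,y_n)$ and apply $U$. This shows that $\cR_n$ is equivalent to observing the design and a vector with conditional law $N(U(Vv_h,0),I)$. Next, $v_h^TSv_{h'}=n\int hh'\,dG$. By (F2), $\cW_n$ is equivalent to observing the design and an independent vector with law $N((0,S^{1/2}v_h),I)$. The total variation distance between $N(m,I)$ and $N(m',I)$ is at most $|m-m'|/\sqrt{2\pi}$. Averaging over the design and using (F3) gives the bound $\max_h|v_h|/\sqrt{2\pi}$. $\Box$

\subsection{Proof of the asymptotic equivalence for Gaussian errors}\label{p2}

{\bf Proof of Lemma \ref{lem:loc}.} Let $\rho>e_m$. Partition $A$ into at most $m$ nonempty sets whose images under $\phi$ have diameter at most $2\rho$. Choose a point $z_j$ in the $j$th set. For $x$ in that set and $h=f-f'$,
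\begin{equation}\label{dec}
h(x)=h(z_j)+\la v_f-v_{f'},\,\phi(x)-\phi(z_j)\ra.
\end{equation}
The first term has a representation (\ref{fact}) in $\RR^m$ with $\gamma_1=\eps\sqrt m$, and the second has one with $\gamma_2=4\rho$. Rescale each representation so that both factors have norm at most $\sqrt{\gamma_i}$. Their direct sum gives a representation with $\gamma_1+\gamma_2$. This proves (i).

With $A=\cX$, (\ref{dec}) shows that the values at $m$ points determine $f\in\cF$ to within $4\rho$. Since $\cF$ is uniformly bounded, it is totally bounded. The closure of $\cF-\cF$ in $L^\infty(G)$ is therefore compact. A sequence in it that tends to zero in $L^2(G)$ has no limit point other than zero, which proves (ii). $\Box$

\medskip\noindent{\bf Proof of Lemma \ref{lem:split}.} For each $f_0$ choose a nearly optimal randomization from $\cE$ to $\cE'$ over $\cN(f_0)$. Keep the first observation, and apply to the second the randomization indexed by $\hat f$. Conditionally on the first observation, the error is at most the local deficiency, up to an arbitrarily small amount, if $f\in\cN(\hat f)$. It is at most one otherwise. The other direction is the same. $\Box$

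\medskip\noindent{\bf Proof of Theorem \ref{th:gauss}.} Let $M$ bound $\cF$ uniformly. Fix $\rho>0$ and a uniform $\rho$-net $f_1,\ldots,f_m$ in $\cF$. Estimate $\int ff_j\,dG$ by $Z_j=n^{-1}\sum_iy_if_j(x_i)$ in $\cR_n$, and by $Z_j=Y(f_j)$ in $\cW_n$. These estimators are unbiased, with variance at most $M^2(M^2+1)/n$.

Let $\hat f\in\cF_0$ minimize $\max_j|Z_j-\int\hat ff_j\,dG|$. With probability $1-o(1)$, uniformly in $\cF_0$ and $f$, we have $|\int(\hat f-f)f_j\,dG|\le2\rho$ for all $j$. Approximating $\hat f$ and $f$ by elements of the net, we obtain
\begin{equation}\label{cons}
\|\hat f-f\|_2^2\le4\rho(1+M).
\end{equation}
Hence $\|\hat f-f\|_{L^\infty(G)}\le\eps:=\omega(2\sqrt{\rho(1+M)})$.

Let $\cN(f_0)=\{f\in\cF_0:\|f-f_0\|_{L^\infty(G)}\le\eps\}$. By Theorem \ref{th:local} and Lemma \ref{lem:loc}(i), the distance between $\cR_k$ and $\cW_k$ over $\cN(f_0)$ is at most $\Psi(\eps)$, for every $k$. With $n_1=\lfloor n/2\rfloor$ and $n_2=n-n_1$, apply Lemma \ref{lem:split} to each step of
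\begin{equation}\label{chain}
\cR_{n_1}\otimes\cR_{n_2}\ \longrightarrow\ \cR_{n_1}\otimes\cW_{n_2}\ \longrightarrow\ \cW_{n_1}\otimes\cW_{n_2},
\end{equation}
computing $\hat f$ from the factor that is not changed. This gives $\limsup_n\Delta(\cR_n,\cW_n;\cF)\le2\Psi(\eps)$. Now let $\rho\to0$. $\Box$

\subsection{Proofs of the non-equivalence results}\label{p3}

{\bf Proof of Theorem \ref{th:lower}(i).} The class contains an infinite set whose mutual uniform distances exceed some $\eps>0$. Put $n_l=l!$ and $c_0=1/(e-1)$. Suppose that $z_1,\ldots,z_{l-1}$ have been chosen. By the pigeonhole principle, two members of this set have a difference $h_l$ with $|h_l(z_j)|\le1/n_l$ for $j<l$. Choose $z_l$ with $|h_l(z_l)|\ge\eps$.

Let $G$ put mass $c_0/n_l$ at $z_l$, $l\ge1$. Along a subsequence, $h_l(z_l)^2/8\to u>0$. At sample size $n_l$, the Hellinger affinities between the two hypotheses in $\cR_{n_l}$ and in $\cW_{n_l}$ are, respectively,
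$$\Big(\int e^{-h_l^2/8}dG\Big)^{n_l}\to e^{-c_0(1-e^{-u})},\qquad e^{-n_l\|h_l\|_2^2/8}\to e^{-c_0u}.$$
Here we used $n_l\sum_{j>l}1/n_j\to0$. The two limits differ. Affinity cannot decrease under randomization, and it is uniformly continuous in total variation. Therefore $\Delta$ cannot tend to zero. $\Box$

\medskip\noindent{\bf Proof of Theorem \ref{th:lower}(ii) and of the second assertion of Theorem \ref{th:dens}.} We adapt the argument of Brown and Zhang (1998). Let $m$ be even, $k=m^d$ and $n=k/2$. Divide the cube into $k$ equal cubes. Let $\psi_j$ be the copy, rescaled to the $j$th cube, of a fixed smooth function $\psi\ne0$ with compact support in $(0,1)^d$ and integral zero. For $\sigma\in\{-1,1\}^k$, put
$$h_\sigma=k^{-1/2}\sum_j\sigma_j\psi_j.$$
Since $s\le d/2$, these functions belong to the given ball when $\psi$ is small enough, and $1+h_\sigma\in\cF^*$.

Give $\sigma$ the uniform prior, and call a guess $\hat\sigma$ successful if $\sum_j\hat\sigma_j\sigma_j>0$. Condition on the design in $\cR_n$, and on the cell counts $N_j$ in $\cD_n$; both are ancillary. In each experiment the cubes are then independent. Guessing each sign by its posterior mode is therefore optimal. The guesses are correct independently, with probabilities $(1+b_j)/2$, where $b_j$ is the total variation distance between the two laws in cube $j$.

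In all cases below, $B=k^{-1/2}\sum_jb_j$ is bounded. By the central limit theorem, the conditional probability of success is $\Phi(B)+o(1)$. In $\cW_n$ and $\cW_n^*$,
$$b_j\sim\sqrt{2/\pi}\,\sqrt n\,\|\psi\|_2/k,\qquad\mbox{so}\quad B\to\|\psi\|_2/\sqrt\pi.$$
In $\cR_n$, $b_j\le\sqrt{2t_j/(\pi k)}$ with $t_j=\sum_i\psi_j^2(x_i)$. At most $n$ of the $t_j$ are nonzero, so
$$B\le\sqrt{2/\pi}\,k^{-1}\Big(n\sum_jt_j\Big)^{1/2}\to\|\psi\|_2/\sqrt{2\pi}\quad\mbox{in probability}.$$
In $\cD_n$, $b_j\le N_jk^{-1/2}\|\psi\|_1$, so $B\le\|\psi\|_2/2$. Both of these bounds are smaller than $\|\psi\|_2/\sqrt\pi$. The Bayes risks therefore stay apart. $\Box$

\medskip\noindent{\bf Proof of Corollary \ref{cor}.} In (i), let $\phi$ be the canonical feature map, so that $|\phi(x)-\phi(x')|=\sup_{f\in\cF}|f(x)-f(x')|$. If $\cF$ is totally bounded, a finite net of $\cF$ shows that $\phi(\cX)$ is totally bounded, and Theorem \ref{th:gauss} applies. Otherwise Theorem \ref{th:lower}(i) applies.

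In (ii), sufficiency follows from Remark \ref{rem:A}, and the case $s\le d/2$ is Theorem \ref{th:lower}(ii). If $s\le d/p$, take a small smooth $\psi\ne0$ supported in $(1/2,1)^d$. The ball contains all the functions $\psi(2^lx)$, $l\ge0$, which have disjoint supports. Apply Theorem \ref{th:lower}(i) to this subclass. $\Box$

\subsection{Proof of the local bound for non-Gaussian responses}\label{p4}

{\bf Proof of Lemma \ref{lem:nong}.} Let $\cH$ be a finite subset of $\cN-f_0$, with $D$ elements. After removing a null set, $|h|\le\delta$ everywhere for all $h\in\cH$.

\medskip\noindent{\it Step 1: embedding the scores.} Given $x$, let $\theta=f_0(x)$, and let $\nu$ be the law of $\ell_\theta$ under $Q_\theta$. Put $m_0=\EE_\theta\max(\ell_\theta,0)$. Draw a pair $(a,b)$ which equals $(0,0)$ with probability $\nu\{0\}$ and otherwise has the distribution
$$m_0^{-1}(a+b)\,\nu(-da)\,\nu(db),\qquad a,b>0.$$
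Let $B$ be an independent Brownian motion, let $\tau$ be its exit time from $(-a,b)$, and put $R=a+b$. By Skorokhod's theorem (Kallenberg, 2002, Chapter 14), $B_\tau$ has law $\nu$ and $\EE(\tau\mid x)=\lambda$.

Write $\EE_u$ for expectation when $B$ has drift $u$. We claim that, for all $u\in\RR$ and all integers $j\ge0$ and $k\ge1$,
\begin{equation}\label{mom}
\EE_u(R^j\tau^k\mid x)\le C_{j,k}\lambda.
\end{equation}
For $u\ne0$, the mean exit time from $(0,1)$, starting at $z$, is
$$\frac1u\Big(\frac{1-e^{-2uz}}{1-e^{-2u}}-z\Big).$$
This function is concave, with slope $1+\coth u-1/u\le2$ at zero and, by symmetry, slope at least $-2$ at one. It is therefore at most $4z(1-z)$, as is also true for $u=0$. By scaling, $\EE_u(\tau\mid a,b)\le4ab$, and the mean exit time from any starting point is at most $R^2$. The Markov property then gives $\EE_u(\tau^k\mid a,b)\le4\,k!\,ab\,R^{2k-2}$. Finally, the law of $(a,b)$ satisfies $\EE(abR^i\mid x)\le2^i\,\EE_\theta|\ell_\theta|^{i+2}$ for $i\ge0$. This proves (\ref{mom}).

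\medskip\noindent{\it Step 2: replacing the responses by stopped Brownian motions.} Draw $y$ from the conditional law of $Q_\theta$ given $\ell_\theta(y)=B_\tau$. Then $(x,y)$ is distributed as one observation under $f_0$. On this probability space, with $u=h(x)$, consider the two densities
$$q_{\theta+u}(y)/q_\theta(y)\qquad\mbox{and}\qquad\Lambda_u=\exp(uB_\tau-u^2\tau/2).$$
The first defines an experiment equivalent to one observation of $\cQ_N$. The second corresponds to giving $B$ drift $u$ until time $\tau$. We have
$$\partial_u^2\sqrt{\Lambda_u}=\sqrt{\Lambda_u}\,\big[(B_\tau-u\tau)^2/4-\tau/2\big].$$
By the Burkholder--Davis--Gundy inequality and (\ref{mom}), its conditional second moment is at most $C\,\EE_u(\tau^2\mid x)\le C\lambda$. Taylor's formula and Assumption B(i) now show that the square roots of both densities are within $C\sqrt\lambda\,u^2$ of $1+uB_\tau/2$ in conditional $L^2$ norm. For $N$ independent copies, the squared Hellinger distance is thus at most $Cn\int\delta^4dG$.

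It remains to compare $\cW_n$ with the following experiment. The marks $\zeta_i=(x_i,a_i,b_i)$, with common law $\bar G$, are known at time zero. Under $\PP_0$, one observes a standard Brownian motion $B$ in $\RR^{N+2D}$, whose first $N$ coordinates define the exit times $\tau_i$. Under $\PP_h$, it has drift
$$m_t(h)=\big((h(x_i)\II(t<\tau_i))_{i\le N},\,0,\,0\big).$$
Put $p_t^h(\zeta)=\PP_h(\tau>t\mid\zeta)$ and $p_t(\zeta)=\PP_0(\tau>t\mid\zeta)$.

\medskip\noindent{\it Step 3: a rotation at each time.} Let $\eps_t=(1+\lceil t\rceil)^{-\max(1,2/\kappa)}$, and define
$$A_t=\{\zeta:\ \delta(x)\le\eps_t,\ \delta(x)R\le1\},\qquad\rho_t(\zeta)=e\,\delta(x)(R+\sqrt t).$$
On $A_t\cap\{\tau>t\}$ we have $|B_t|\le R$ and $\delta^2t\le1$. For $|u|\le\delta$, the likelihood ratio $\exp(uB_t-u^2t/2)$ is therefore at most $e$ and differs from one by at most $\rho_t$. Hence
\begin{equation}\label{pt}
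p_t^h\le e\,p_t,\qquad|p_t^h-p_t|\le\rho_t\,p_t\qquad\mbox{on }A_t.
\end{equation}

By Lemma \ref{lem:loc}(i), we can write $h(x)=\la v_{h,t},\phi_t(\zeta)\ra$ on $A_t$, in $\RR^D$, with $|\phi_t|\le1$ and $|v_{h,t}|\le2\Psi(\eps\wedge\eps_t)$. We set $\phi_t=0$ outside $A_t$ and take these objects piecewise constant in $t$. Now change coordinates by
$$J_t=N\int\rho_t^2\,\phi_t\phi_t^Tp_t\,d\bar G,\qquad\tilde\phi_t=(I+J_t)^{-1/2}\phi_t,\qquad\tilde v_{h,t}=(I+J_t)^{1/2}v_{h,t}.$$
The inner products are unchanged, $|\tilde\phi_t|\le1$, and
\begin{equation}\label{car}
N\int\rho_t^2\,\tilde\phi_t\tilde\phi_t^Tp_t\,d\bar G\preceq I,\qquad|\tilde v_{h,t}|^2=|v_{h,t}|^2+N\int_{A_t}\rho_t^2h^2p_t\,d\bar G.
\end{equation}

Let $V_t$ have rows $\tilde\phi_t(\zeta_i)^T\II(t<\tau_i)$, and put $S_t=N\int\tilde\phi_t\tilde\phi_t^Tp_t\,d\bar G$. Under $\PP_h$ the rows are independent and identically distributed. With $F_t=\EE_hV_t^TV_t-S_t$, (\ref{pt}) gives
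$$\EE_h(V_t^TV_t-S_t)^2\preceq N\int\tilde\phi_t\tilde\phi_t^Tp_t^h\,d\bar G+F_t^2\preceq eS_t+F_t^2.$$
By (\ref{pt}), (\ref{car}) and the Cauchy--Schwarz inequality, for all $z$ and $v$,
$$|z^TF_tv|\le N\int\rho_t\,|\la z,\tilde\phi_t\ra|\,|\la v,\tilde\phi_t\ra|\,p_t\,d\bar G\le|z|\,|S_t^{1/2}v|.$$
Thus $F_t^2\preceq S_t$, and Lemma \ref{lem:key} applies under every $\PP_h$ with $K=4$. The resulting matrix $U_t$ is a Borel function of $(V_t,S_t)$. It is therefore progressively measurable and does not depend on $h$.

\medskip\noindent{\it Step 4: the Gaussian experiment.} Choose deterministic vectors $c_t(h)\in\RR^D$, Borel in $t$, with $\la c_t(h),c_t(h')\ra=N\int_{A_t^c}hh'p_t\,d\bar G$. Define
$$m_t'(h)=\big(U_t^T(0,S_t^{1/2}\tilde v_{h,t}),\ c_t(h)\big)\in\RR^{N+2D}.$$
The inner products $\la m'_t(h),m'_t(h')\ra=N\int hh'p_t\,d\bar G$ are deterministic. Since $\EE_0(\tau\mid x)=\lambda$, their integrals over $t$ equal $n\int hh'\,dG$. Under $\PP_0$, the integrals $\int_0^\infty\la m_t'(h),dB_t\ra$ are therefore jointly Gaussian with this covariance. By (F2), the laws $\PP'_h$ with densities
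$$\exp\Big(\int_0^\infty\la m'_t(h),dB_t\ra-\frac n2\|h\|_2^2\Big)$$
form an experiment equivalent to $\cW_n$.

By Girsanov's theorem, the Kullback--Leibler divergence of $\PP_h$ from $\PP'_h$ is $\frac12\EE_h\int_0^\infty|m_t-m_t'|^2dt$. Separate the coordinates with $\zeta_i\in A_t$ from the others. Lemma \ref{lem:key} and (\ref{car}) give
$$\EE_h|m_t-m_t'|^2\le32\,\Psi(\eps\wedge\eps_t)^2+8N\int\rho_t^2h^2p_t\,d\bar G+N\int_{A_t^c}h^2(2p_t^h+p_t)\,d\bar G.$$
We integrate the three terms over $t$. By (\ref{poly}), the first is at most $C\eps^\kappa(1+t)^{-2}$, so it contributes $C\eps^\kappa$. By (\ref{mom}), the second contributes at most
$$CN\int\delta^4\,\EE_0(R^2\tau+\tau^2\mid x)\,dG\le Cn\int\delta^4dG.$$
For the third, note that $1\le\delta^2(\eps_t^{-2}+R^2)$ on $A_t^c$ and that $\eps_t^{-2}$ grows polynomially in $t$. So (\ref{mom}), applied with $u=h(x)$ and with $u=0$, again gives $Cn\int\delta^4dG$. Pinsker's inequality, (F3) and Step 2 complete the proof. $\Box$

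\subsection{Construction of the preliminary estimator}\label{p5}

{\bf Proof of Lemma \ref{lem:pilot}.} Lowering $s$ if necessary, we assume that it is not an integer. Put $g=\mu\circ f$ in $\cQ_N$ and $g=f$ in $\cW_n$. These functions are bounded in $C^s$, and $|f-f'|\le C|g-g'|$ pointwise.

\medskip\noindent{\it Step 1: linear functionals.} For every $\psi\in L^2(G)$ and every integer $1\le m\le n$, both experiments admit an estimator $Z$ with
\begin{equation}\label{mm}
\PP\Big(\Big|Z-\int g\psi\,dG\Big|>C\|\psi\|_2\sqrt{m/n}\Big)\le e^{-m/4}.
\end{equation}
In $\cW_n$, take $Z=Y(\psi)$. In $\cQ_N$, use the median of means. Form $m$ groups of size $\lfloor N/m\rfloor$, and average $\psi(x_i)T(y_i)/\lambda$ in each group. Each average is unbiased, with variance at most $2K_0m\|\psi\|_2^2/n$. Chebyshev's and Hoeffding's inequalities give (\ref{mm}) for the median.

\medskip\noindent{\it Step 2: polynomials on one cube.} We use a version of the argument of Kiefer and Wolfowitz (1960) with bounded weights. Let $r$ be the dimension of the space of polynomials of degree at most $\lfloor s\rfloor$. Let $Q$ be a cube with $G(Q)\ge\alpha>0$. We claim that there are a weight $0\le w\le1/\alpha$ on $Q$ with $\int w\,dG=1$, and a set $E\subset Q$ with $G(E)<\alpha$, such that each such polynomial $P$ satisfies
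\begin{equation}\label{kw}
P(x)^2\le r\int P^2w\,dG\qquad\mbox{for $G$-almost every }x\in Q\setminus E.
\end{equation}

Let the vector $\pi(x)$ list a basis of these polynomials modulo $G$-null functions on $Q$, and let $r'\le r$ be its length. Maximize the determinant of $M(w)=\int\pi\pi^Tw\,dG$ over the weak-$*$ compact convex set of admissible weights. The maximum is positive, since $w=1/G(Q)$ is admissible. At a maximizer put $k(x)=\pi(x)^TM(w)^{-1}\pi(x)$. Differentiating $\log\det M$ shows that $\int kw'\,dG\le r'$ for every admissible $w'$. If $E=\{x\in Q:k(x)>r'\}$ had mass at least $\alpha$, the weight $w'=\II_E/G(E)$ would violate this inequality. So $G(E)<\alpha$, and (\ref{kw}) follows from the Cauchy--Schwarz inequality.

\medskip\noindent{\it Step 3: all scales.} Fix a large integer $b$. For $l\ge0$, put
$$\eta_l=2^{-ls},\qquad m_l=b(l+1),\qquad\alpha_l=m_l/(n\eta_l^2).$$
Partition $[0,1]^d$ into dyadic cubes of side $2^{-l}$. If $G(Q)<\alpha_l$, put $E=Q$. Otherwise take $w$ and $E$ from Step 2 with $\alpha=\alpha_l$, and choose a basis $(P_j)$ of the polynomials that is orthonormal in $L^2(w\,dG)$. In this case $m_l\le n$ and $\|P_jw\|_2^2\le1/\alpha_l$. By (\ref{mm}), $\int gP_jw\,dG$ can be estimated to within $C\eta_l$, except with probability $e^{-m_l/4}$.

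Only finitely many cubes are of the second kind. Choose $b$ so that $\sum_lr2^{ld}e^{-b(l+1)/4}\le\beta$. Let $\hat f$ be the first element of $\cF_0$ for which $\hat g$ agrees with all these estimates to the stated accuracy, or an arbitrary element if there is none. With probability at least $1-\beta$ the true $f$ qualifies, and then
$$\Big|\int(\hat g-g)P_jw\,dG\Big|\le C\eta_l$$
for all the cubes concerned and all $j$.

On each such cube, $\hat g-g$ is uniformly within $C\eta_l$ of a Taylor polynomial $P$. Since $\int|P_j|w\,dG\le1$, it follows that $\int P^2w\,dG\le C\eta_l^2$. Let $E_l$ be the union of the sets $E$ at level $l$. By (\ref{kw}), for some $C_1\ge1$ and all $l$,
\begin{equation}\label{env}
|\hat f-f|\le C_1\eta_l\quad G\mbox{-a.e. outside }E_l,\qquad G(E_l)\le2^{ld}\alpha_l.
\end{equation}

For fixed $l$, $\alpha_l\to0$ as $n\to\infty$. Thus (\ref{env}) implies $\|\hat f-f\|_2\le r_n$ for a deterministic sequence $r_n\to0$. By Lemma \ref{lem:loc}(ii), $\|\hat f-f\|_{L^\infty(G)}\le\eps_n:=\omega(r_n)\to0$. Put
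$$\delta_n(x)=\min\big(\eps_n,\ C_1\inf\{\eta_l:x\notin E_l\}\big),\qquad\inf\emptyset=\infty.$$
Then $|\hat f-f|\le\delta_n$ almost everywhere, and $\{\delta_n>C_1\eta_l\}\subset E_l$. Once $\eps_n\le1$, summing over the level sets of $\delta_n$ gives
$$n\int\delta_n^4\,dG\le Cn\sum_{l:\,C_1\eta_l<\eps_n}\eta_l^4\,2^{ld}\alpha_l=Cb\sum_{l:\,C_1\eta_l<\eps_n}(l+1)\,2^{-l(2s-d)}.$$
Because $s>d/2$, the last sum is the tail of a convergent series, and it tends to zero. $\Box$

\subsection{Proofs of the theorems in Section \ref{sec:nong}}\label{p6}

{\bf Proof of Theorem \ref{th:nong}.} Split the $N$ observations into two halves, and replace them successively by white noise as in (\ref{chain}). In each step, compute the estimator of Lemma \ref{lem:pilot} from the unchanged factor, and let $\cN(f_0)$ be the neighbourhood given by its envelope. The two halves have comparable sizes, so the local distances tend to zero by Lemma \ref{lem:nong}. Lemma \ref{lem:split} gives $\limsup\Delta\le2\beta$, and $\beta>0$ is arbitrary. All the bounds have the stated uniformity. $\Box$

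\medskip\noindent{\bf Proof of Theorem \ref{th:dens}.} The second assertion was proved in Section \ref{p3}, so let $s>d/2$. The functions $2\sqrt f$, $f\in\cF^*$, are bounded in $C^s$ and take values in a compact interval $\Theta\subset(0,\infty)$.

Let $Q_\theta$ be the Poisson law with mean $\lambda\theta^2/4$. Its score is $\ell_\theta=2y/\theta-\lambda\theta/2$, which has variance $\lambda$, and $\EE_\theta y^k\le C_k\lambda$ for $k\ge1$. It follows that
$$\partial_\theta^2\sqrt{q_\theta}=\sqrt{q_\theta}\,(\ell_\theta^2/4+\partial_\theta\ell_\theta/2)$$
has squared norm at most $C\lambda$. So Assumption B holds with $T=y$ and $\mu(\theta)=\theta^2/4$, with constants independent of $\lambda$. Take $\lambda=n/N$ and the regression function $2\sqrt f$. By Theorem \ref{th:nong},
\begin{equation}\label{un}
\sup_{N\ge n}\Delta(\cQ_N,\cW_n^*)\to0\quad\mbox{as }n\to\infty.
\end{equation}

For fixed $n$, compare one observation of $\cQ_N$ with the following pair. With probability $\lambda$, let $y=1$ and $x\sim f\,dG$; otherwise let $y=0$ and $x\sim G$. The squared Hellinger distance between the two laws is $O(\lambda^2)$. For $N$ copies it is $O(n^2/N)$. These $N$ copies are equivalent to a sample from $f\,dG$ whose size is binomial with parameters $N$ and $n/N$. That size converges in total variation to a Poisson variable with mean $n$. Thus $\Delta(\cQ_N,\cP_n)\to0$ as $N\to\infty$, and (\ref{un}) yields $\Delta(\cP_n,\cW_n^*)\to0$.

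It remains to remove the Poisson sample size (compare Low and Zhou, 2007). Fix $z>1$ and put $k=z\sqrt n$. Discarding observations and using Chebyshev's inequality, we obtain
$$\dfc(\cD_n,\cP_{n-k})\le z^{-2},\qquad\dfc(\cP_{n+k},\cD_n)\le z^{-2}+o(1).$$
We also have $\Delta(\cW_n^*,\cW_{n\pm k}^*)\to0$. Indeed, split off a common factor $\cW^*_{n/2}$. By (\ref{cons}), it locates $2\sqrt f$ to within any fixed $r>0$ in $L^2(G)$, with probability tending to one. On a neighbourhood of that radius, subtract the centre and normalize the noise. The remaining factors are then within total variation distance
$$\big|\sqrt{n/2\pm k}-\sqrt{n/2}\big|\,r\le\sqrt2\,zr.$$
Apply Lemma \ref{lem:split} and let $r\to0$.

The triangle inequality for deficiencies now gives $\limsup_n\Delta(\cD_n,\cW_n^*)\le z^{-2}$. Letting $z\to\infty$ completes the proof. $\Box$

\end{document}
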